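\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\Nm}{\mathbf{N}}
\DeclareMathOperator{\Sel}{Sel}
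\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}

\title{Undecidability of abelian extensions of $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the ring of integers of every abelian extension $L$ of $\Q$ is definable in the field $L$, by a single first-order formula without parameters. Combined with recent theorems of C.~Springer and of B.~Mazur, K.~Rubin and A.~Shlapentokh about these rings, this shows that $\Z$ is definable in $L$. In particular, the maximal abelian extension $\Q^{\rm ab}$ has undecidable first-order theory. Norm forms cannot detect the valuations of $\Q^{\rm ab}$. We replace them by $2$-coverings of quadratic twists of elliptic curves, on which we find rational points by means of Heegner points. No unproved conjecture is used.
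\end{abstract}

\section{Introduction}

The decision problem for a field asks for an algorithm that determines which first-order sentences hold in it. J.~Robinson \cite{Rob49,Rob59} proved that there is no such algorithm for $\Q$, nor for any number field. Some very large fields of algebraic numbers do admit one. This is so for the algebraic numbers and the real algebraic numbers, by A.~Tarski, and for the totally real numbers, by M.~Fried, D.~Haran and H.~V\"olklein \cite{FHV}. Locating the boundary among the infinite algebraic extensions is a problem that goes back to J.~Robinson. Its counterpart over $\F_p(t)$ was taken up by C.~Mart\'inez-Ranero, D.~Salcedo and J.~Utreras \cite{MSU} and by A.~Shlapentokh and C.~Springer \cite{SS}. One of the best known open cases is the field generated by all roots of unity (see the survey \cite{Koe}).

\begin{quote}
\textbf{Problem.} Is the first-order theory of the field $\Q^{\rm ab}$ decidable?
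\end{quote}

The usual route to the undecidability of a field $L$ has two steps: define the ring of integers $\cO_L$ in $L$, and then define $\Z$ in $\cO_L$. For abelian fields the second step was completed recently. C.~Springer \cite{Spr} defined $\Z$ in the ring of integers of $\Q^{\rm ab}$, and B.~Mazur, K.~Rubin and A.~Shlapentokh \cite{MRS26} did so for every abelian extension of $\Q$.

The first step has been carried out by C.~Videla \cite{Vid}, K.~Fukuzaki \cite{Fuk} and A.~Shlapentokh \cite{Shl}, under hypotheses that bound the power of some prime in the local degrees of $L$. This gives, for example, the undecidability of the abelian extensions with finitely many ramified primes \cite{Shl} and of the constructible numbers \cite{MRS24}. These definitions, like those of \cite{MSU,SS}, rest on the Hasse principle for norm forms. They cannot reach $\Q^{\rm ab}$. That field has cohomological dimension one, so every norm map between its finite extensions is surjective.

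The aim of this paper is to carry out the first step for all abelian extensions, and so to answer the Problem in the negative.

We begin by reducing the task to that of defining sufficiently many $p$-adic squares. Call a subset of a totally real number field $F$ \emph{abundant} if, roughly speaking, it contains all quotients of a positive proportion of the prime elements of $F$ (see Section~\ref{sec:abundant}). Let $\cO_{F,p}$ be the ring of elements of $F$ that are integral at every place above $p$. Sums and products of sets are taken elementwise.

\begin{mainthm}[Theorem \ref{thm:additive}]\label{main:additive}
Let $H\subseteq F^\times$ be abundant and let $\pi\in\cO_F\setminus H$ be nonzero. Let $B\subseteq F$ contain $1/(h-\pi)$ for all $h\in H$. Suppose also that $B$ contains elements that are arbitrarily large at any given finite set of places not above $p$, and bounded away from zero at the places above $p$. Put $B_1=B-B+B-B$ and $B_2=BB_1+BB_1$. Then $B_2B_2$ contains $p^k\cO_{F,p}$ for some $k$.
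\end{mainthm}

The number of ring operations here does not depend on $F$. This is what allows one formula to serve in a field of infinite degree.

Next we obtain abundant sets from elliptic curves. An elliptic curve $E$ over a real abelian number field $F$ is \emph{admissible} if it has multiplicative reduction at some odd place and is a quadratic twist of $y^2=f(x)$, where $f\in\Q[x]$ is an irreducible monic cubic of negative discriminant. We identify the $2$-torsion of each quadratic twist $E^d$ with $E[2]$, and write $\delta\colon E^d(F)\to H^1(F,E[2])$ for the Kummer map.

\begin{mainthm}[Theorem \ref{thm:twists}]\label{main:twists}
Let $E/F$ be admissible and let $z\in\Sel_2(E/F)$. There are nonzero classes $s_1,s_2\in H^1(F,E[2])$ with $s_1+s_2=z$, and $D_1,D_2\in F^\times$, with the following property. If
\[
Z=\{d\in F^\times:\ s_1\in\delta(E^{D_1d}(F))\text{ and }s_2\in\delta(E^{D_2d}(F))\},
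\]
then the set of products of four elements of $Z$ is abundant.
\end{mainthm}

Together these results give the following.

\begin{mainthm}[Theorem \ref{thm:main}]\label{main:main}
There are formulas in the language of rings, without parameters, that define $\cO_L$ and $\Z$ in every abelian extension $L$ of $\Q$. Hence every such field has undecidable first-order theory. In particular, $\Q^{\rm ab}$ is undecidable.
\end{mainthm}

Main Theorem \ref{main:twists} is close in spirit to the Hasse principle for Kummer varieties, which Y.~Harpaz and A.~Skorobogatov \cite{HS} obtain by the method of P.~Swinnerton-Dyer assuming the finiteness of Shafarevich--Tate groups. Over $\Q$, the finiteness needed for elliptic curves has recently been announced \cite{OAI}; see \cite{CTS} for consequences. We must work over fields of unbounded degree, and we do not use that result. Instead, we start from twists of analytic rank one and alter their Selmer groups while keeping their Heegner points of infinite order.

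Several of our tools are borrowed. The control of $2$-Selmer groups follows B.~Mazur and K.~Rubin \cite{MR} and their work with Z.~Klagsbrun \cite{KMR}. The use of norm relations to propagate nonvanishing through a family of twists appears in work of Y.~Tian \cite{Tia}, of D.~Kriz and C.~Li \cite{KL}, and of D.~Kriz and A.~Nordentoft \cite{KN}. Proposition~\ref{prop:descent} adapts an argument of V.~Kolyvagin \cite{Kol}. Main Theorem~\ref{main:additive} combines Schnirelmann's method with an idea of A.~Fish \cite{Fis}.

Section \ref{sec:criterion} contains a definability criterion and Main Theorem \ref{main:additive}. Sections \ref{sec:selmer} and \ref{sec:heegner}, which involve no logic and do not depend on Section \ref{sec:criterion}, prove Main Theorem \ref{main:twists}. Section \ref{sec:main} proves Main Theorem \ref{main:main} and needs only the statements of the earlier results.

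\section{A criterion for definability of the ring of integers}\label{sec:criterion}

\subsection{Bounded neighbourhoods}

Let $L$ be an algebraic extension of $\Q$, and let $\cO_{L,p}$ be the ring of elements that are integral at every place above $p$. A subset of $L$ is \emph{$p$-bounded} if it lies in some $p^{-k}\cO_{L,p}$. It is a \emph{$p$-neighbourhood} if it contains some $p^k\cO_{L,p}$.

\begin{proposition}\label{prop:criterion}
Let $L/\Q$ be abelian and let $\varphi(x,\bar y)$ be a formula of the language of rings. Suppose that for each prime $p$ some choice of the parameters $\bar y$ defines a $p$-bounded $p$-neighbourhood in $L$. Then $\cO_L$ is defined in $L$ by a formula without parameters that depends only on $\varphi$.
\end{proposition}

\begin{proof}
Fix $p$. After scaling by one more parameter, we have a definable $p$-neighbourhood $\cN\subseteq p\cO_{L,p}$. Put $\ell=2$ if $p$ is odd and $\ell=3$ if $p=2$.

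The ramification index of $p$ in an abelian number field divides $(p-1)p^j$ for some $j$, so its $\ell$-part is bounded. Choose a number field in $L$ for which this $\ell$-part is maximal, and in it an element $\varpi$ that is a uniformizer at all places above $p$. Then $w(\varpi)>0$ and $w(\varpi)\notin\ell\, w(L^\times)$ for every valuation $w$ of $L$ above $p$. Let
\[
D=\{x\in L:\ \exists y\neq0\ \exists \nu\in\cN\ \ 1+\varpi x^\ell=(1+\nu)y^\ell\}.
\]
Note that $w(\varpi x^\ell)$ is never zero. If it is negative for some $w\mid p$, then $w(1+\varpi x^\ell)\notin\ell\,w(L^\times)$, so $x\notin D$. If it is positive for all $w\mid p$, then $x\in D$ by Hensel's lemma and weak approximation in $\Q(\varpi,x)$. It follows that
\[
\cO_{L,p}=\{y\in L:\ yD\subseteq D\}.
\]
Indeed $1\in D$, so an element of the right side has all its powers in $D$.

Thus one definable family of subsets of $L$, depending only on $\varphi$, contains all the rings $\cO_{L,p}$. Each of them is a directed union of principal ideal domains, hence a B\'ezout domain, and has fraction field $L$. Being a B\'ezout subring with fraction field $L$ is a first-order condition on the parameters. Any such subring is integrally closed, so it contains $\cO_L$. Therefore $\cO_L$ is the intersection of the members of the family that satisfy this condition.
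\end{proof}

\subsection{Abundant sets}\label{sec:abundant}

Let $F$ be a totally real number field of degree $n$. Write $\|a\|$ for the largest absolute value of a conjugate of $a$. Implied constants do not depend on $X$.

\begin{definition}
A set $H\subseteq F^\times$ is \textbf{abundant} if there is a nonzero ideal $\mathfrak b$ of $\cO_F$ such that, for all large $X$, there is a set $\cA\subseteq\cO_F$ with these properties:
\begin{itemize}
\item $|\cA|\gg X^n/\log X$, and $\|a\|\le X$ for all $a\in\cA$;
\item for $a\in\cA$, the ideal $a\mathfrak b^{-1}$ is integral and its norm is a prime number larger than $X^{1/2}$;
\item $a'/a\in H$ for all $a,a'\in\cA$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:dense}
Let $H$ be abundant and let $\pi\in\cO_F\setminus H$ be nonzero. For all large $X$ there are a nonzero $b\in\cO_F$ with $\|b\|\le(1+\|\pi\|)X$ and a set $\cD\subseteq\{a\in\cO_F:\|a\|\le2X\}$ with $|\cD|\gg X^n$, such that each element of $b^{-1}\cD$ is a difference of two numbers of the form $1/(h-\pi)$ with $h\in H$.
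\end{lemma}

\begin{proof}
For $b\in\cO_F$ let $\cA_b=\{a\in\cA: b+\pi a\in\cA\}$. If $a\in\cA_b$, then $h=(b+\pi a)/a$ lies in $H$. Hence $b\ne0$, $a/b=1/(h-\pi)$ and $\|b\|\le(1+\|\pi\|)X$. There are $O(X^n)$ such $b$, and $\sum_b|\cA_b|=|\cA|^2$. By H\"older's inequality,
\[
\sum_b|\cA_b|^4\gg X^{5n}/(\log X)^8.
\]

Let $\mathcal E_b$ be the number of solutions of $a_1+a_2=a_3+a_4$ in $\cA_b$. Then $\sum_b\mathcal E_b$ counts the points $(b,a_1,a_2,a_3)\in\cO_F^4\cong\Z^{4n}$ at which the eight pairwise non-proportional linear forms $a_i$, $b+\pi a_i$ take values in $\cA$. These points have size $O(X)$. At each of them, the product of the eight norms has no prime factor up to $X^{1/2}$ other than those of $\Nm\mathfrak b$. Modulo a large prime $q$, this product vanishes on a proportion $8\rho(q)/q+O(q^{-2})$ of the residue classes, where $\rho(q)$ is the number of primes of $F$ of norm $q$. By the prime ideal theorem this is a sieve of dimension eight, and Selberg's upper bound sieve \cite{HR} gives
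\[
\sum_b\mathcal E_b\ll X^{4n}/(\log X)^8.
\]

So some $b$ has $|\cA_b|^4/\mathcal E_b\gg X^n$. By the Cauchy--Schwarz inequality, $\cD=\cA_b-\cA_b$ has at least $|\cA_b|^4/\mathcal E_b$ elements.
\end{proof}

\begin{theorem}\label{thm:additive}
Let $H$ and $\pi$ be as in Lemma \ref{lem:dense}, and put $R=\cO_{F,p}$. Let $B\subseteq F$ and $k_1\ge0$ satisfy the following:
\begin{enumerate}[{\rm (a)}]
\item $1/(h-\pi)\in B$ for all $h\in H$;
\item for each finite set $T$ of places not above $p$, archimedean or not, and each $C>0$, there is a nonzero $\lambda\in B$ with $p^{k_1}/\lambda\in R$ and $|\lambda|_v>C$ for all $v\in T$.
\end{enumerate}
Put $B_1=B-B+B-B$ and $B_2=BB_1+BB_1$. Then $B_2B_2\supseteq p^kR$ for some $k$.
\end{theorem}

\begin{proof}
\textbf{Claim:} For each $l\ge1$ there is an integer $J(l)$ such that, for all $y_1,\dots,y_l\in p^{k_1}R$, some integer $1\le j\le J(l)$ satisfies $jy_1,\dots,jy_l\in B_2$.

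Take $X$, $b$, $\cD$ from Lemma \ref{lem:dense}. Suppose that the entries of $t\in\cO_F^{2l}$ have size at most $X/J$. The sets $\cD^{2l}+jt$, for $0\le j\le J$, have $\gg X^{2ln}$ elements each, and all lie in a box with $O(X^{2ln})$ points. Thus two of them meet, once $J=J(l)$ exceeds a bound independent of $X$ and $t$. For some $1\le j\le J$, all entries of $jt/b$ then lie in $B_1$.

Now let the $y_i$ be given. By (b), choose $\lambda_1\in B$ such that $y_i/\lambda_1\in R$ and $\|y_i/\lambda_1\|(1+\|\pi\|)\le1/(2J)$ for all $i$. By (b) again, choose $\lambda_2\in B$ so that all $y_i/\lambda_2$ are integral at the finitely many primes where some $y_i/\lambda_1$ is not. Then $y_i\in\lambda_1\cO_F+\lambda_2\cO_F$, and we can write
\[
y_ib=\lambda_1t_i+\lambda_2t_i',\qquad t_i,t_i'\in\cO_F.
\]
We may reduce $t_i'$ modulo the fixed nonzero ideal $\cO_F\cap\lambda_1\lambda_2^{-1}\cO_F$. Then $\|t_i'\|=O(1)$ and $\|t_i\|\le X/(2J)+O(1)$. For large $X$ the previous paragraph applies to the $2l$ numbers $t_i,t_i'$. It gives $jy_i=\lambda_1(jt_i/b)+\lambda_2(jt_i'/b)\in B_2$, proving the Claim.

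Put $J=J(1)$. Applying the Claim to the numbers $p^{k_1}J!/j$, we find an integer $m\geq1$ with $mp^{k_1}J!/j\in B_2$ for all $1\le j\le J$. For each $y\in p^{k_1}R$, some $1\le j\le J$ has $jy\in B_2$. Hence $mp^{k_1}J!\,y\in B_2B_2$. Integers prime to $p$ are units of $R$, so the theorem follows.
\end{proof}

\section{Selmer groups in families of twists}\label{sec:selmer}

In this section and the next, $F$ is a real abelian number field, $E/F$ is admissible, and $z\in\Sel_2(E/F)$. Let $v_0$ be an odd place of multiplicative reduction. Let $\Sigma_0$ consist of the real places, the places above $2$ and the places of bad reduction.

Put $V=E[2]$ and fix a complex conjugation $\tau\in G_F$. The largest abelian subfield of the splitting field of $f$ is imaginary quadratic. Hence $G_F$ maps onto ${\rm GL}(V)\cong S_3$. Every complex conjugation acts as a transposition, so $H^1(F_v,V)=0$ for real $v$.

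\subsection{Some results on quadratic twists}

A subspace of a nondegenerate quadratic space over $\F_2$ is \emph{Lagrangian} if it has half the dimension and the form vanishes on it. We use the following facts from \cite{PR}, \cite[\S\S3, 5]{KMR} and \cite[\S2]{MR}.
\begin{itemize}
\item Each $H^1(F_v,V)$ carries a quadratic form whose bilinear form $\langle\,,\rangle$ is the Tate pairing. The Kummer image of $E^d(F_v)$ is Lagrangian for every $d$.
\item If $v\notin\Sigma_0$, then $\dim H^1(F_v,V)=2\dim E(F_v)[2]$. The Kummer image of $E^d(F_v)$ is the unramified subgroup if $F(\sqrt d)/F$ is unramified at $v$, and is a complement of that subgroup otherwise.
\item For finite $\Sigma\supseteq\Sigma_0$, the classes of $H^1(F,V)$ unramified outside $\Sigma$ form a finite group, whose image in $\bigoplus_{v\in\Sigma}H^1(F_v,V)$ is Lagrangian.
\end{itemize}

The curve $E$ has no complex multiplication, because of $v_0$. It is modular, as are its twists, by \cite{BCDT} and cyclic base change. So the next two theorems apply to every quadratic twist $A$ of $E$.

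\begin{theorem}[\cite{FH}, Theorem B]\label{thm:FH}
Let $S$ be a finite set of places containing the real places and the bad places of $A$. Prescribe the class of $d$ in $F_v^\times/F_v^{\times2}$ for each $v\in S$; this determines the root number of $A^d$. Then some $d\in F^\times$ in these classes has ${\rm ord}_{s=1}L(A^d/F,s)\le1$.
\end{theorem}

The root number in question is $\prod_{v\in S}w_v(A^d)\chi_{d,v}(-1)$, where $w_v$ is the local root number and $\chi_d$ is the character of $F(\sqrt d)/F$. It changes if we change the sign of $d$ at one real place. It also changes if, at one place of multiplicative reduction of $A$, we exchange the two unramified classes of $d$.

\begin{theorem}[\cite{Zha}, Theorem A]\label{thm:zhang}
Suppose that $A$ has a place of multiplicative reduction and that ${\rm ord}_{s=1}L(A/F,s)\le1$. Then this order is the rank of $A(F)$, and the Shafarevich--Tate group of $A/F$ is finite.
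\end{theorem}

In that case $\dim\Sel_2(A/F)$ has the parity of the rank, by the Cassels--Tate pairing.

\subsection{Common complements}

Two Lagrangians $\Lambda,\Lambda'$ have the \emph{same parity} if $\dim\Lambda/(\Lambda\cap\Lambda')$ is even. In a nonzero space this is an equivalence relation with two classes. In dimension four, each class consists of three pairwise complementary Lagrangians.

Let $I$ be a subspace on which the form vanishes. The image $\Lambda_I$ of $\Lambda\cap I^\perp$ in $I^\perp/I$ is Lagrangian. Its preimage in $I^\perp$ is a Lagrangian that meets $\Lambda$ in codimension $\dim I-\dim(I\cap\Lambda)$; this determines the parity of $\Lambda_I$. If $U'$ is the preimage of a Lagrangian complement of $\Lambda_I$, then $U'\cap\Lambda=I\cap\Lambda$.

\begin{lemma}\label{lem:complement}
Let $\Lambda_1,\dots,\Lambda_4$ be Lagrangians of the same parity in a space $W'$.
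\begin{enumerate}[{\rm (a)}]
\item $\Lambda_1$ and $\Lambda_2$ have a common Lagrangian complement.
\item Let $\Pi,\Pi'$ be complementary Lagrangians in a space $P$ of dimension four. Then $\Lambda_1\oplus\Pi$, $\Lambda_2\oplus\Pi$, $\Lambda_3\oplus\Pi'$ and $\Lambda_4\oplus\Pi'$ have a common Lagrangian complement in $W'\perp P$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\dim W'=2k\ge6$, the form vanishes on $(2^k-1)(2^{k-1}+1)>4(2^k-1)$ nonzero vectors. One of them lies in no $\Lambda_j$. Let $I$ be its span and pass to $I^\perp/I$. Repeating this, we may assume that $\dim W'\le4$. Then (a) is clear.

For (b), choose a common complement $\Gamma$ of $\Lambda_1,\Lambda_2$ and a common complement $\Gamma'$ of $\Lambda_3,\Lambda_4$. If $\Gamma=\Gamma'$, add to it the third Lagrangian in the class of $\Pi$ and $\Pi'$. Otherwise $\dim W'=4$ and $\Gamma,\Gamma'$ are complementary. Then take the graph of an isometry $W'\to P$ that carries $\Gamma$ to $\Pi$ and $\Gamma'$ to $\Pi'$.
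\end{proof}

\subsection{Four initial twists}\label{sec:initial}

Put $\widetilde F=F(E[2^\infty])F^{\rm ab}$, and let $C_0$ be the kernel of $H^1(F,V)\to H^1(\widetilde F,V)$. The group $\Gal(\widetilde F/F(E[2^\infty]))$ is central in $\Gal(\widetilde F/F)$, so it has no nonzero equivariant map to $V$. Hence $C_0$ is split by $F(E[2^\infty])$. It follows that
\[
C=C_0+\F_2z
\]
is unramified outside $\Sigma_0$, and is finite.

Since $H^1(S_3,V)=0$, the Chebotarev theorem gives disjoint finite sets $Y_1,Y_2$ of primes outside $\Sigma_0$ such that $C$ injects into $\bigoplus_{v\in Y_i}H^1(F_v,V)$ for each $i$. Choose two more primes $\ft,\fu\notin\Sigma_0$ that split completely in $F(V)$ and at which $C$ vanishes. We take the residue characteristic of $\ft$ larger than $2[F:\Q]+1$.

We say that $d$ is ramified at $v$ if $F(\sqrt d)/F$ is. By Theorem \ref{thm:FH}, choose successively:
\begin{itemize}
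\item $d_1$, a square at the finite places of $\Sigma_0$, at $Y_2$ and at $\ft$, and ramified at $Y_1$ and $\fu$;
\item $d_2$, a square at the finite places of $\Sigma_0$, at $\ft$ and at all primes where $d_1$ is ramified, and ramified at $Y_2$;
\item $\eta_1,\eta_2$, totally negative, squares at $Y_1\cup Y_2\cup\{\fu\}$, ramified at $\ft$ and unramified at $v_0$.
\end{itemize}
Adjusting the real signs of $d_i$ and the class of $\eta_i$ at $v_0$, we can do this so that $A_i=E^{d_i}$ has analytic rank one and $A_i^{\eta_i}$ has analytic rank zero. Put $K_i=F(\sqrt{\eta_i})$.

Let $\Sigma\supseteq\Sigma_0$ be a finite set containing all primes where some $d_i$ or $\eta_i$ is ramified. Put $W=\bigoplus_{v\in\Sigma}H^1(F_v,V)$, and let $U$ be the group of global classes unramified outside $\Sigma$. The kernel of $U\to W$ is finite and can only shrink as $\Sigma$ grows. By Chebotarev it is zero for all sufficiently large $\Sigma$. We take $\Sigma$ that large and regard $U$ as a Lagrangian of $W$.

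Let $\Lambda_i,\Lambda_i'\subseteq W$ be the sums of the local Kummer images of $A_i$ and $A_i^{\eta_i}$. Their intersections with $U$ are the $2$-Selmer groups of these curves. By Theorem \ref{thm:zhang},
\begin{equation}\label{eq:parity}
\dim(U\cap\Lambda_i)\text{ is odd},\qquad\dim(U\cap\Lambda_i')\text{ is even}.
\end{equation}

\begin{proposition}\label{prop:target}
There are a Lagrangian $U'\supseteq C$ of the same parity as $U$, and nonzero $w_1,w_2\in W$ with $w_1+w_2=z$, such that $U'\cap\Lambda_i=\F_2w_i$ and $U'\cap\Lambda_i'=0$ for $i=1,2$.
\end{proposition}

\begin{proof}
Let $w_1$ agree with $z$ at the primes where $d_2$ is ramified, be a nonzero unramified class at $\ft$, and be zero elsewhere. Put $w_2=w_1+z$. Then $w_i\in\Lambda_i$, and $w_i$ vanishes at $Y_i$. The components of $w_1$ are unramified classes at primes outside $\Sigma_0$. So the quadratic form vanishes on
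\[
I=C+\F_2w_1=C+\F_2w_2.
\]
If $c\in C$ and either $c$ or $c+w_i$ lies in $\Lambda_i\cup\Lambda_i'$, then $c$ vanishes at $Y_i$, so $c=0$. Also $w_i\notin\Lambda_i'$, because of its component at $\ft$. Thus $I\cap\Lambda_i=\F_2w_i$ and $I\cap\Lambda_i'=0$.

Comparing with \eqref{eq:parity}, we see that the four Lagrangians induced in $I^\perp/I$ have the same parity. The space $P=H^1(F_\fu,V)$ has dimension four and is an orthogonal summand of $I^\perp/I$. In it, $\Lambda_1$ and $\Lambda_1'$ have the same component, and $\Lambda_2$ and $\Lambda_2'$ share a complementary one. Lemma \ref{lem:complement}(b) gives a common complement; let $U'$ be its preimage. It has the required intersections. It has the parity of $U$, since both meet $\Lambda_1$ in odd dimension.
\end{proof}

\subsection{A family with constant Selmer groups}

We now construct arbitrarily large groups of twists in which \emph{every} nontrivial twist has the effect of replacing $U$ by $U'$.

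By Lemma \ref{lem:complement}(a), $U$ and $U'$ have a common Lagrangian complement $U^*$. Then $U'=\{x+\beta x:x\in U\}$ for a linear map $\beta\colon U\to U^*$. The form $\langle x,\beta y\rangle$ on $U$ is alternating, and its radical contains $C$. Putting it in normal form, we find $u_k^+,u_k^-\in U^*$, orthogonal to $C$, with
\begin{equation}\label{eq:beta}
\beta x=\sum_{k=1}^{k_0}\left(\langle x,u_k^+\rangle u_k^-+\langle x,u_k^-\rangle u_k^+\right).
\end{equation}
We may assume $k_0\ge1$, since zero vectors are allowed.

Let $N,r\ge1$. Fix a modulus supported on $\Sigma$ such that local elements congruent to $1$ are squares at every place of $\Sigma$. Let $M$ be the compositum of its ray class field with $F(E[2^{N+1}])$. Then $M\subseteq\widetilde F$ is unramified outside $\Sigma$ and contains $\sqrt{d_i}$ and $\sqrt{\eta_i}$.

\begin{definition}
A \textbf{Kolyvagin prime} is a prime $\fq\notin\Sigma$ whose Frobenius in $M/F$ is conjugate to $\tau$.
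\end{definition}

For such a prime, $H^1(F_\fq,V)$ is a hyperbolic plane. Its nonzero isotropic vectors are an unramified class $\epsilon_\fq$ and a ramified class $\epsilon_\fq^*$. The latter spans the Kummer image of every twist ramified at $\fq$.

Order the set $\cI=\{1,\dots,r\}\times\{1,\dots,k_0\}\times\{+,-\}$ in any way. For $\alpha=(j,k,\pm)$ put $u_\alpha=u_k^\pm$. Define a symmetric matrix $\mu$ over $\F_2$, indexed by $\cI$, as follows: the entry joining $(j,k,+)$ and $(j',k,-)$ is $1$ if $j\le j'$, and all other entries are $0$.

\begin{definition}
A sequence of distinct Kolyvagin primes $\fq_\alpha$, indexed by an initial segment of $\cI$, is \textbf{adapted} if for each $\alpha$
\[
\loc_{\fq_\alpha}x=\langle x,u_\alpha\rangle\epsilon_{\fq_\alpha}\quad(x\in U),\qquad
\loc_{\fq_\alpha}c_{\alpha'}=\mu_{\alpha\alpha'}\epsilon_{\fq_\alpha}\quad(\alpha'<\alpha).
\]
Here $c_\alpha$ is the global class, unramified outside $\Sigma\cup\{\fq_\alpha\}$, with image $u_\alpha$ in $W$ and $\epsilon^*_{\fq_\alpha}$ at $\fq_\alpha$.
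\end{definition}

The first condition ensures that $c_\alpha$ exists. Indeed, the classes unramified outside $\Sigma\cup\{\fq_\alpha\}$ form a Lagrangian of $W\perp H^1(F_{\fq_\alpha},V)$ that contains $U$ with codimension one. There are exactly two such Lagrangians, obtained by adjoining $(0,\epsilon_{\fq_\alpha})$ or $(u_\alpha,\epsilon^*_{\fq_\alpha})$. The first is excluded because $U\to W$ is injective.

\begin{lemma}\label{lem:extend}
Given an incomplete adapted sequence, let $C'$ be the span of $U$ and the classes $c_{\alpha'}$ defined so far. There is $g\in G_M\tau$ such that the sequence can be continued by any new prime outside $\Sigma$ whose Frobenius agrees with $g$ on the splitting field of $C'$ over $M$.
\end{lemma}

\begin{proof}
We must realize a given linear form $\phi\colon C'\to\F_2$ as localization at the new prime. It vanishes on $C_0$, so it factors through the image $\overline{C'}$ of $C'$ in ${\rm Hom}(G_M,V)$. As $V$ is absolutely irreducible, the evaluation map $G_M\to{\rm Hom}(\overline{C'},V)$ is surjective. Choose $h\in G_M$ such that $c(h)$ has image $\phi(c)$ in $V/(\tau-1)V=\F_2$ for all $c\in C'$. Localization at a prime with Frobenius $g=h\tau$ is given by the image of $c(h)+c(\tau)$ in this quotient. Finally, $c(\tau)\in\ker(\tau+1)=(\tau-1)V$.
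\end{proof}

Suppose that $(\fq_\alpha)_{\alpha\in\cI}$ is adapted. For $J\subseteq\{1,\dots,r\}$, let $\cI_J$ be the set of indices with first coordinate in $J$, and put $\fe_J=\prod_{\alpha\in\cI_J}\fq_\alpha$. The Artin symbol of $\fe_{\{j\}}$ in the ray class field is $\tau^{2k_0}=1$. So this ideal has a generator $e_j$ that is a square at all places of $\Sigma$. Put $e_J=\prod_{j\in J}e_j$.

\begin{proposition}\label{prop:cube}
For every nonempty $J$ there are nonzero $s_1,s_2\in H^1(F,V)$ with $s_1+s_2=z$ such that, for $i=1,2$,
\[
\Sel_2(A_i^{e_J}/F)=\F_2s_i,\qquad\Sel_2(A_i^{e_J\eta_i}/F)=0.
\]
\end{proposition}

\begin{proof}
Since $\langle u_\alpha,u_{\alpha'}\rangle=0$, global reciprocity for $c_\alpha$ and $c_{\alpha'}$ shows that $\loc_{\fq_\alpha}c_{\alpha'}=\mu_{\alpha\alpha'}\epsilon_{\fq_\alpha}$ holds for $\alpha'>\alpha$ as well.

Outside $\Sigma$ the four curves have the same local conditions. Let $U_J$ be the group of global classes satisfying them. It consists of the classes $x+\sum_{\alpha\in\cI_J}t_\alpha c_\alpha$, with $x\in U$ and $t_\alpha\in\F_2$, such that
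\[
\langle x,u_\alpha\rangle+\sum_{\alpha'\in\cI_J}\mu_{\alpha\alpha'}t_{\alpha'}=0\qquad(\alpha\in\cI_J).
\]
For each $k$ these equations form two unitriangular systems, so each $x$ gives exactly one solution. The equations for $\alpha=(\min J,k,+)$ and $\alpha=(\max J,k,-)$ read
\[
\sum_{j\in J}t_{(j,k,-)}=\langle x,u_k^+\rangle,\qquad\sum_{j\in J}t_{(j,k,+)}=\langle x,u_k^-\rangle.
\]
By \eqref{eq:beta}, the class has image $x+\beta x$ in $W$. Thus $U_J$ maps isomorphically onto $U'$. For $x=z$ all $t_\alpha$ vanish, so $z\in U_J$. Now apply Proposition \ref{prop:target}, and let $s_i\in U_J$ be the preimage of $w_i$.
\end{proof}

\section{Heegner points on the twists}\label{sec:heegner}

The aim of this section is to prove the following.

\begin{theorem}\label{thm:twists}
There are nonzero $s_1,s_2\in H^1(F,V)$ with $s_1+s_2=z$, and $D_1,D_2\in F^\times$, such that the products of four elements of
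\[
Z=\{d\in F^\times:\ s_i\in\delta(E^{D_id}(F))\text{ for }i=1,2\}
\]
form an abundant set.
\end{theorem}

\subsection{Sketch of the proof}

Proposition \ref{prop:cube} supplies twists with the right Selmer groups. We have to show that one of them has the corresponding rational points.
\begin{itemize}
\item We choose the adapted sequence so that a Kolyvagin class involving all its primes is, up to a constant, no more divisible by $2$ than the initial Heegner point.
\item That class is measured by the value at $J=\emptyset$ of an integral combination of characters. If $r$ is large, some other value is also not very divisible by $2$ (Lemma \ref{lem:characters}). This gives a large Kolyvagin class on a twist by some $e_J$ with $J\ne\emptyset$.
\item That twist has Selmer rank one, so its Heegner point has infinite order (Proposition \ref{prop:descent}).
\item Further twisting at primes that do not affect Selmer groups gives many elements of $Z$.
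\end{itemize}

\subsection{Heegner systems}

Let $A$ be a quadratic twist of $E$ and let $K$ be $K_1$ or $K_2$. Since $K/F$ is ramified at $\ft$, the group $G_K$ still maps onto ${\rm GL}(V)$. So $A$ has no point of order $2$ over any abelian extension of $K$.

\begin{definition}
Consider squarefree products $\fn$ of odd primes of $F$ that are inert in $K$ and good for $A$, with finitely many primes excluded. A \textbf{Heegner system} for $(A,K)$ assigns to each $\fn$ a finite abelian extension $K[\fn]/K$, increasing with $\fn$, and a point $y_\fn\in A(K[\fn])$, with these properties.
\begin{enumerate}
\item[{\rm (H1)}] $K[\fn]/K[1]$ is unramified outside $\fn$, with group $G_\fn=\prod_{\fq\mid\fn}G_\fq$. The factor $G_\fq=\Gal(K[\fn]/K[\fn/\fq])$ is the inertia group at $\fq$ and is cyclic of order $\Nm\fq+1$. The prime $\fq\cO_K$ splits completely in $K[\fn/\fq]$. If $d\in F^\times$ is unramified at all primes not dividing $\fn$, then $\sqrt d\in K[\fn]$.
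\item[{\rm (H2)}] $\Tr_{G_\fq}y_\fn=a_\fq y_{\fn/\fq}$, where $a_\fq$ is the trace of the Frobenius endomorphism $\Fr$ of $A$ modulo $\fq$.
\item[{\rm (H3)}] $y_\fn\equiv\Fr(y_{\fn/\fq})$ modulo every prime above $\fq$.
\end{enumerate}
We write $\cG_\fn=\Gal(K[\fn]/K)$. The \textbf{basic point} is $y_K=\Tr_{K[1]/K}y_1$.
\end{definition}

\begin{proposition}\label{prop:heegner}
Each pair $(A_i,K_i)$ has a Heegner system whose basic point has infinite order.
\end{proposition}

\begin{proof}
The function $L(A_i/K_i,s)$ has a simple zero at $s=1$. The Gross--Zagier formula of X.~Yuan, S.~Zhang and W.~Zhang, with the theorem of Tunnell and Saito \cite[Theorems 1.2 and 1.3]{YZZ}, then gives a Shimura curve parametrizing $A_i$ and a point on it with complex multiplication by $K_i$ whose trace to $A_i(K_i)$ has infinite order.

J.~Nekov\'a\v r \cite[\S4]{Nek} attaches to any such point a family satisfying (H1)--(H3), up to a unit index that divides $[K_i^\times\cap\widehat F^\times\widehat\cO_{K_i}^\times:F^\times]$. The field $K[\fn]$ is the class field of $K_i^\times\widehat F^\times Z_\fn$, where $Z_\fn\subseteq\widehat\cO_{K_i}^\times$ is open and consists at each $\fq\mid\fn$ of the units of the order of conductor $\fq$. The character $\chi_d\circ\Nm_{K_i/F}$ is trivial on this group, which gives the last assertion of (H1).

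It remains to see that the index is one. If $x$ lies in the intersection, then $x/\bar x$ is a root of unity. As $K_i/F$ is ramified at $\ft$, whose residue characteristic exceeds $2[F:\Q]+1$, we have $x/\bar x=\pm1$. The sign $-1$ would give $x$ odd valuation above $\ft$, which is impossible.
\end{proof}

We fix these two systems. From now on $\Sigma$ is taken large enough to contain their excluded primes and the primes that ramify in $K_i[1]/F$.

Heegner systems can be twisted. Suppose that the primes where $e\in F^\times$ is ramified are those dividing one of our products $\fe$. Identify $A^e$ with $A$ over $F(\sqrt e)$. For $\fn$ prime to $\fe$ put
\begin{equation}\label{eq:twist}
y_\fn^e=\chi_e(\fn)\sum_{g\in G_\fe}\chi_e(g)\,g\,y_{\fn\fe}\ \in A^e(K[\fn]).
\end{equation}
Twisting multiplies both $a_\fq$ and $\Fr$ by $\chi_e(\fq)$, so this is a Heegner system for $(A^e,K)$.

\subsection{Kolyvagin classes}

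In this subsection $K=K_i$, $\eta=\eta_i$, and $A$ is $A_i$ or a twist $A_i^{e_J}$, with the system just described. The letter $\fn$ denotes a squarefree product of Kolyvagin primes of good reduction for $A$. For $x$ of $2$-power order, $o(x)$ denotes the base $2$ logarithm of its order.

At a Kolyvagin prime, Frobenius acts on $A[2^{N+1}]$ as $\pm\tau$. Hence $2^{N+1}$ divides $a_\fq$ and $\Nm\fq+1$, and $G_{K_\fq}$ acts trivially on $A[2^N]$. Choose a generator $\sigma_\fq$ of $G_\fq$. Put $D_\fq=\sum_{j=1}^{\Nm\fq}j\sigma_\fq^j$ and $D_\fn=\prod_{\fq\mid\fn}D_\fq$, so that
\begin{equation}\label{eq:D}
(\sigma_\fq-1)D_\fq=\Nm\fq+1-\Tr_{G_\fq}.
\end{equation}
By (H2), the point $P(\fn)=\sum_{s\in\cG_\fn/G_\fn}sD_\fn y_\fn$ is invariant under $\cG_\fn$ modulo $2^NA(K[\fn])$. Since $A(K[\fn])[2]=0$, its Kummer class is the restriction of a unique class $\kappa(\fn)\in H^1(K,A[2^N])$, which has the same order. The next lemma is standard for odd primes \cite{McC}. We include the proof because it is essential that (c) loses no factor of $2$.

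\begin{lemma}\label{lem:local}
\begin{enumerate}[{\rm (a)}]
\item If $A=A_i$, then $\kappa(\fn)$ is unramified outside $\Sigma$ and $\fn$.
\item There is a constant $c_1$, independent of $N$, $\fn$ and $e_J$, such that $2^{c_1}\kappa(\fn)$ satisfies the Selmer condition at every place not dividing $\fn$.
\item For $\fq\mid\fn$, the class $\loc_\fq\kappa(\fn)$, its restriction to inertia, and $\loc_\fq\kappa(\fn/\fq)$ all have the same order.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $K[\fn]$ the class comes from a point, which gives (a). For $v\nmid\fn$, its image in $H^1(K_v,A)$ is split by an extension whose ramification index divides $[K[1]:K]$. After multiplication by that degree, it is split by an unramified extension. It is then killed by the Tamagawa number of $A/K_v$ \cite[Proposition I.3.8]{Mil}. That number does not depend on $e_J$ when $v$ lies above $\Sigma$, and is at most $4$ otherwise. This gives (b).

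For (c), fix a prime above $\fq$ and denote reduction by a tilde. The inertia group $G_\fq$ acts trivially on reductions, so $D_\fq$ acts on them as $\Nm\fq(\Nm\fq+1)/2$, a multiple of $2^N$. Hence $P(\fn)$ is divisible by $2^N$ over the completion of $K[\fn]$. By (H1), $\loc_\fq\kappa(\fn)$ is therefore a homomorphism $G_\fq\to A[2^N]$, and its order is that of its value at $\sigma_\fq$.

The class $\kappa(\fn)$ is represented by the cocycle
\[
g\longmapsto(g-1)\frac{P(\fn)}{2^N}-\frac{(g-1)P(\fn)}{2^N},
\]
where the second division takes place in $A(K[\fn])$. For $g$ in inertia, the first term reduces to zero. Choose a point $Q$ on the reduced curve with $2^NQ=\widetilde P(\fn/\fq)$. By \eqref{eq:D}, (H2) and (H3), the value at $\sigma_\fq$ reduces to $-((\Nm\fq+1)\Fr-a_\fq)Q$. On the other hand, $\loc_\fq\kappa(\fn/\fq)$ is unramified, and its value at Frobenius reduces to $(\Fr^2-1)Q$. These two points have the same order, because
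\[
\Fr\circ\big((\Nm\fq+1)\Fr-a_\fq\big)=\Nm\fq\,(\Fr^2-1).\qedhere
\]
\end{proof}

Let $M'=M(A[2^N])$; thus $M'=M$ if $A=A_i$. A class $\kappa\in H^1(K,A[2^N])$ restricts to a homomorphism on $G_{M'}$. Given $g\in G_{M'}\tau$ and finitely many such classes, the Chebotarev theorem gives infinitely many Kolyvagin primes $\fq$ at which each $\loc_\fq\kappa$ is unramified, with value $\kappa(g^2)$ at Frobenius.

\begin{lemma}\label{lem:cheb}
\begin{enumerate}[{\rm (a)}]
\item There is a constant $c_0$, depending only on $E/F$, such that $o(\kappa|_{G_{M'}})\ge o(\kappa)-c_0$.
\item Let $\cH\subseteq G_{M'}$ be a closed normal subgroup of $G_F$ and let $g\in G_{M'}\tau$. Then $\Phi(h)=\kappa((hg)^2)-\kappa(g^2)$ is a homomorphism on $\cH$, and $o(\Phi(h))\ge o(\kappa|_\cH)$ for some $h\in\cH$. In particular, $o(\kappa((hg)^2))\ge o(\kappa|_\cH)$ for some $h\in\cH$.
\end{enumerate}
\end{lemma}

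\begin{proof}
By Serre's open image theorem \cite{Ser}, some $\gamma\in G_F$ acts on $E[2^\infty]$ as a scalar $u\neq\pm1$. Then $\gamma^2$ is central in $\Gal(\widetilde F/K)$ and acts on $A[2^N]$ as $u^2$. So $u^2-1$ kills $H^1(\widetilde F/K,A[2^N])$, which proves (a).

For (b), we have $\Phi(h)=\kappa(h)+\tau\kappa'(h)$, where $\kappa'(h)=\tau^{-1}\kappa(ghg^{-1})$. Both $\kappa$ and $\kappa'$ are $G_K$-equivariant homomorphisms on $\cH$. By Nakayama's lemma, $G_K$ spans ${\rm End}(A[2^N])$. So the image of $(\kappa,\kappa')$ is stable under the diagonal action of this ring.

Take $(x,x')$ in the image with $o(x)=o(\kappa|_\cH)$. Take a linear form $\omega\colon A[2^N]\to\Z/2^N$ with $o(\omega(x))=o(x)$. Since $\tau$ is a transposition on $V$, the module $A[2^N]$ has a basis of the form $b,\tau b$. Applying the endomorphism $\omega(\cdot)b$ shows that $\Phi$ takes the value $\omega(x)b+\omega(x')\tau b$, whose order is at least that of $x$. For the last assertion, use either this $h$ or $h=1$.
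\end{proof}

\begin{proposition}\label{prop:descent}
Suppose that $\dim\Sel_2(A/F)=1$ and $\Sel_2(A^\eta/F)=0$. Put $c_2=2c_0+c_1+4$. If $\fn$ has at most $j$ prime factors, then $o(\kappa(\fn))\le o(\kappa(1))+jc_2$.
\end{proposition}

\begin{proof}
Let $o_j$ be the maximum of $o(\kappa(\fn))$ over all $\fn$ with at most $j$ prime factors. We show that $o_j\le o_{j-1}+c_2$. We may assume $o_j>o_{j-1}$. Let $\fn$ attain $o_j$; it has exactly $j\ge1$ prime factors. Fix one of them, $\fq_0$.

\emph{Two auxiliary classes.} Let $A'$ be $A$ or $A^\eta$. For $l\le N$, let $S_l\subseteq H^1(F,A'[2^l])$ be the Selmer group with no condition at $\fq_0$. Then $S_l=S_N[2^l]$. The group $H^1(F_{\fq_0},A'[2^l])$ has order $4^l$, so by Poitou--Tate duality the image of $S_l$ in it has order $2^l$. The kernels of these localization maps increase with $l$. Hence $|S_N|>|S_{N-1}|$, and $S_N$ has an element of order $2^N$. Restricting these elements to $K$, for $A'=A$ and $A'=A^\eta$, gives classes $c^+,c^-\in H^1(K,A[2^N])$ of order $2^N$. They satisfy the Selmer conditions away from $\fq_0$.

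\emph{A new prime.} Apply Lemma \ref{lem:cheb}, with $g=\tau$ and $\cH=G_{M'}$, to each $\kappa\in\{c^+,c^-,\kappa(\fn)\}$. The set of $h$ with $o(\Phi(h))\le o(\kappa)-c_0-2$ is empty or a subgroup of index at least $4$. Three such sets do not cover $G_{M'}$. So there is a Kolyvagin prime $\fl\nmid\fn$, good for $A$, with
\[
o(\loc_\fl c^\pm)\ge N-c_0-1,\qquad o(\loc_\fl\kappa(\fn))\ge o_j-c_0-1.
\]
The value of $c^\pm$ at Frobenius lies in $(1\pm\tau)A[2^N]$. These two groups are cyclic of order $2^N$, and their sum contains $2A[2^N]$. Hence $\loc_\fl c^+$ and $\loc_\fl c^-$ span a group containing $2^{c_0+2}H^1_{\rm ur}(K_\fl,A[2^N])$.

\emph{Vanishing at the primes of $\fn$.} Let $S=\Sel_{2^N}(A/K)$. By corestriction, $(1-\tau)S$ comes from $\Sel_{2^N}(A^\eta/F)=0$, and $(1+\tau)S$ comes from the cyclic group $\Sel_{2^N}(A/F)$. So $2S$ is cyclic.

Put $t=o_{j-1}+c_1+1$, and let $\fq\mid\fn$. By Lemma \ref{lem:local}(b) and (c), both $2^t\kappa(\fn)$ and $2^t\kappa(\fn\fl/\fq)$ lie in $2S$, and the first vanishes at $\fq$. By the maximality of $o(\kappa(\fn))$, the second is a multiple of the first, so it also vanishes at $\fq$. By Lemma \ref{lem:local}(c) again, $2^t\kappa(\fn\fl)$ vanishes at $\fq$.

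\emph{Reciprocity.} The class $2^t\kappa(\fn\fl)$ vanishes at all primes of $\fn$ and satisfies the Selmer conditions away from $\fn\fl$. So its local pairing with $c^\pm$ is zero at every place other than $\fl$, and therefore also at $\fl$. The unramified subgroup is its own annihilator. Hence $2^{t+c_0+2}\kappa(\fn\fl)$ is unramified at $\fl$. Lemma \ref{lem:local}(c) now gives $o_j-c_0-1\le t+c_0+2$, as required.
\end{proof}

\subsection{Nonvanishing in the family}

We need one more elementary lemma.

\begin{lemma}\label{lem:characters}
Let $\Theta$ be an integral combination of characters of a finite elementary abelian $2$-group. If some value of $\Theta$ is not divisible by $2^{m+1}$, then this holds on a proportion at least $2^{-m}$ of the group.
\end{lemma}

\begin{proof}
In coordinates $x_j\in\{0,1\}$, each character is a product of factors $1-2x_j$. So modulo $2^{m+1}$, $\Theta$ is a nonzero multilinear polynomial of degree at most $m$. Choose a monomial of maximal degree, and fix the variables outside it arbitrarily. What remains is a nonzero multilinear polynomial in at most $m$ variables, so it has a nonzero value.
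\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twists}]
\emph{Step 1: the constants.} Write $\kappa_i$ for the classes attached to $(A_i,K_i)$. By Proposition \ref{prop:heegner} and Lemma \ref{lem:cheb}(a), there is an $m$, independent of $N$, such that $o(\kappa_i(1)|_{G_M})\ge N-m$ for $i=1,2$. Put $r=2m+1$ and $\nu=|\cI|=2rk_0$. Then fix
\[
N>2m+\nu+2\nu c_2.
\]

\emph{Step 2: the primes.} We construct an adapted sequence one prime at a time. Along with it we construct products $\fn_1,\fn_2$ of Kolyvagin primes, each divisible by the primes of the sequence chosen so far, such that
\begin{equation}\label{eq:large}
o(\kappa_i(\fn_i)|_{G_M})\ge N-m.
\end{equation}
We start with $\fn_1=\fn_2=1$.

At each stage, Lemma \ref{lem:cheb}(b) gives distinct new Kolyvagin primes $\fl_1,\fl_2$ with $o(\loc_{\fl_i}\kappa_i(\fn_i))\ge N-m$. Let $\cH_i\subseteq G_M$ be the closed normal subgroup of $G_F$ generated by the inertia groups above $\fl_i$. By Lemma \ref{lem:local}(c),
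\[
o(\kappa_i(\fn_i\fl_i)|_{\cH_i})\ge N-m.
\]
Take $C'$ and $g$ from Lemma \ref{lem:extend}. By Lemma \ref{lem:cheb}(b), after multiplying $g$ by an element of $\cH_1$ we have $o(\kappa_1(\fn_1\fl_1)(g^2))\ge N-m$. After a further multiplication by an element of $\cH_2$, the same holds for $\kappa_2(\fn_2\fl_2)$. Neither change affects the splitting field of $C'$ over $M$, which is unramified at $\fl_1$ and $\fl_2$. The second does not affect the value of $\kappa_1(\fn_1\fl_1)$, which is unramified above $\fl_2$.

By Chebotarev, the sequence can thus be continued by a new prime $\fq$ with $o(\loc_\fq\kappa_i(\fn_i\fl_i))\ge N-m$ for both $i$. Replace $\fn_i$ by $\fn_i\fl_i\fq$. Inertia at $\fq$ lies in $G_M$, so Lemma \ref{lem:local}(c) shows that \eqref{eq:large} persists. At the end, each $\fn_i$ has $2\nu$ prime factors.

\emph{Step 3: a nontrivial twist.} Fix $i$, and write $A,K,\fn$ for $A_i,K_i,\fn_i$. By \eqref{eq:large}, there is a homomorphism $\psi\colon A(K[\fn])\to\Z/2^N$ with $\psi(P(\fn))$ not divisible by $2^{m+1}$. Put
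\[
\theta=\sum_{g\in\cG_\fn}\psi(gy_\fn)\,g^{-1}\in(\Z/2^N)[\cG_\fn].
\]
For $\rho\in\Z[\cG_\fn]$, the value $\psi(\rho y_\fn)$ is the coefficient of the identity in $\rho\theta$.

By (H2), $\theta$ is killed by $\Tr_{G_\fq}$ for every $\fq\mid\fn$. The group ring is free over $\bigotimes_{\fq\mid\fn}(\Z/2^N)[G_\fq]$. In each tensor factor, the kernel of the trace is the ideal generated by $\sigma_\fq-1$, which is a direct summand as a $\Z/2^N$-module. Therefore
\[
\theta\equiv\theta_i'\prod_{\fq\mid\fn}(\sigma_\fq-1)\pmod{2^N}\qquad\text{for some }\theta_i'\in\Z[\cG_\fn].
\]

Let $J\subseteq\{1,\dots,r\}$ and $\fn'=\fn/\fe_J$. By (H1), $\chi_J=\chi_{e_J}$ is a character of $\cG_\fn$. It is trivial on $G_{\fn'}$, and $\chi_J(\sigma_\fq)=-1$ for $\fq\mid\fe_J$. By \eqref{eq:twist}, the point $P(\fn')$ of the system twisted by $e_J$ is, up to sign,
\[
P_J=\sum_{s\in\cG_\fn/G_{\fn'}}\chi_J(s)\,sD_{\fn'}y_\fn.
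\]
By \eqref{eq:D}, $D_{\fn'}\prod_{\fq\mid\fn'}(\sigma_\fq-1)\equiv\pm\Tr_{G_{\fn'}}$ modulo $2^N$. It follows that
\begin{equation}\label{eq:value}
\psi(P_J)\equiv\pm2^{|\cI_J|}\chi_J(\theta_i')\pmod{2^N}.
\end{equation}

The subsets $J$ form a group under symmetric difference. The function $\Theta(J)=\chi_J(\theta_1')\chi_J(\theta_2')$ is an integral combination of its characters. By \eqref{eq:value}, $\Theta(\emptyset)$ is not divisible by $2^{2m+1}$. Since $r=2m+1$, Lemma \ref{lem:characters} gives a \emph{nonempty} $J$ with the same property.

Fix this $J$ and put $D_i=d_ie_J$. By \eqref{eq:value}, each of the two twisted systems has a Kolyvagin class, involving at most $2\nu$ primes, with $o\ge N-2m-\nu>2\nu c_2$. By Propositions \ref{prop:cube} and \ref{prop:descent}, its class $\kappa(1)$ is nonzero. Torsion has odd order, so the basic point of $(E^{D_i},K_i)$ has infinite order for $i=1,2$. Let $s_1,s_2$ be the classes given by Proposition \ref{prop:cube}.

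\emph{Step 4: many twists.} From now on we use the two twisted systems. Let $\Sigma'$ consist of $\Sigma$ and the primes of $\fe_J$. A group is not the union of two proper subgroups, so some $\gamma\in G_F$ is even on $V$ and nontrivial on both $K_1$ and $K_2$. Multiplying by a commutator, we may assume that $\gamma$ has order $3$ on $V$.

Let $\mathcal P$ be the set of primes outside $\Sigma'$, of prime norm, whose Frobenius is conjugate to $\gamma$ in the compositum of $K_1K_2F(V)$ with a sufficiently deep ray class field for $\Sigma'$. This set has positive density. Each $\fq\in\mathcal P$ is inert in $K_1$ and $K_2$, has odd $a_\fq$, and satisfies $H^1(F_\fq,V)=0$.

Fix $\fq_0\in\mathcal P$ and put $\mathfrak b=(\Nm\fq_0)^2\fq_0^{-1}$. For $\fq\in\mathcal P$, the ideal $\mathfrak b\fq$ has a generator $\varpi_\fq$ that is a square at all places of $\Sigma'$. Multiplying by the square of a unit, we may assume $\|\varpi_\fq\|\ll(\Nm\fq)^{1/n}$, where $n=[F:\Q]$. Let $\cA_0$ be the set of the $\varpi_\fq$ with $\|\varpi_\fq\|\le X$ and $\Nm\fq>X^{1/2}$. For large $X$ it has $\gg X^n/\log X$ elements. Let $\mathcal S$ be the subgroup of $F^\times/F^{\times2}$ that it generates, and let $\fn$ be the product of $\fq_0$ and the corresponding primes $\fq$.

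Twisting by $d\in\mathcal S$ changes no local Kummer image. Hence
\begin{equation}\label{eq:selmer}
\Sel_2(E^{D_id}/F)=\F_2s_i,\qquad\Sel_2(E^{D_id\eta_i}/F)=0.
\end{equation}
Put $y_i(d)=\sum_{g\in\cG_\fn}\chi_d(g)\,gy_\fn\in E^{D_id}(K_i)$, using the $i$-th system. By (H2), $y_i(1)$ is an odd multiple of the basic point. There is no $2$-torsion over $K_i[\fn]$, so this point is no more divisible by $2$ there than over $K_i$. Thus there are an $m'$, independent of $X$, and homomorphisms $\psi_i\colon E^{D_i}(K_i[\fn])\to\Z$ such that
\[
\Theta(d)=\psi_1(y_1(d))\,\psi_2(y_2(d))
\]
is not divisible by $2^{m'+1}$ at $d=1$. By Lemma \ref{lem:characters}, both points $y_i(d)$ have infinite order for a proportion at least $2^{-m'}$ of the $d\in\mathcal S$. For such $d$, \eqref{eq:selmer} forces $E^{D_id}(F)$ to have rank one and Kummer image $\F_2s_i$. So the set $Z_0$ of classes in $\mathcal S$ that lie in $Z$ has density at least $2^{-m'}$.

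Choose a maximal family of disjoint translates $tZ_0$ in $\mathcal S$. It has at most $2^{m'}$ members, and the corresponding sets $tZ_0Z_0$ cover $\mathcal S$. One of these sets contains the classes of a subset $\cA\subseteq\cA_0$ with $|\cA|\ge2^{-m'}|\cA_0|$. Every quotient of two elements of $\cA$ is then a product of four elements of $Z$.
\end{proof}

\section{Undecidability of abelian extensions in the language of rings}\label{sec:main}

We now combine the previous sections.

\begin{theorem}\label{thm:main}
There are formulas of the language $\{0,1,+,\times\}$, without parameters, that define $\cO_L$ and $\Z$ in every abelian extension $L$ of $\Q$. In particular, the first-order theory of $L$ is undecidable.
\end{theorem}

The passage from $\cO_L$ to $\Z$ is the following result. The case $L=\Q^{\rm ab}$ is due to C.~Springer \cite{Spr}.

\begin{theorem}[\cite{MRS26}, \S1]\label{thm:MRS}
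There is a first-order formula without parameters that defines $\Z$ in the ring of integers of every abelian extension of $\Q$.
\end{theorem}

So it suffices to define $\cO_L$. The field $L(\zeta_{12})$ is $L[x]/(g)$ for any irreducible factor $g$ of $x^4-x^2+1$ over $L$, so it is uniformly interpretable in $L$. Moreover $\cO_L=L\cap\cO_{L(\zeta_{12})}$. We may therefore assume that $L$ contains $\sqrt{-1}$ and $\sqrt{-3}$. Let $L^+$ be its real subfield.

Fix a prime $p$. All embeddings $\iota\colon L\to\overline\Q_p$ have the same image. Let $\Omega$ be the compositum of that image with $\Q_p^{\rm ur}$. It is a henselian field, abelian over $\Q_p$. We will use repeatedly that $x\in\Omega$ is a square if $|x-1|<|4|$.

\begin{lemma}\label{lem:pi}
There are a number field $F_0\subseteq L^+$ and $\pi\in\cO_{F_0}$ such that, for every $\iota$, the element $\iota\pi$ is not a square in $\Omega$.
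\end{lemma}

\begin{proof}
Let $k=\iota(L^+)\Q_p$. One of $\sqrt{-1},\sqrt{-3}$ lies in $\Q_p^{\rm ur}$, so $\Omega=k\Q_p^{\rm ur}$. Suppose that every quadratic extension of $k$ lies in $\Omega$. Then the maximal pro-$2$ extension of $k$ is procyclic and unramified, so it is abelian over $\Q_p$. This is impossible, since $\Q_p$ has nonabelian Galois $2$-extensions.

So some $\pi_0\in k$ is not a square in $\Omega$, and neither is any conjugate of $\pi_0$ over $\Q_p$. Choose $F_0$ with $\pi_0\in\iota(F_0)\Q_p$. Every completion of $F_0$ above $p$ is isomorphic to this field. By weak approximation, choose $\pi\in F_0$ in the square class of $\pi_0$ in each of them. Finally, multiply $\pi$ by a square to make it integral.
\end{proof}

It follows that
\begin{equation}\label{eq:gap}
|y^2-\iota\pi|\ge|4\,\iota\pi|\qquad\text{for all }y\in\Omega\text{ and all }\iota.
\end{equation}

Let $p'\neq p$ be an odd prime. By weak approximation there is an irreducible monic cubic $f\in\Q[x]$ of negative discriminant such that:
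\begin{itemize}
\item $y^2=f(x)$ has multiplicative reduction at $p'$;
\item $f$ has three roots $\xi_1,\xi_2,\xi_3\in\Q_p$, and $|\xi_1|,|\xi_2|,|\xi_3+1|<|16|$.
\end{itemize}
Again by weak approximation, choose $x_0\in F_0$ such that $(x_0-\xi_1)(x_0-\xi_2)$ is in the square class of $\pi$ at every place above $p$, and $f(x_0)$ is a square at every place above $p'$. The curve
\[
E\colon\ f(x_0)y^2=f(x)
\]
is admissible over every number field $F$ with $F_0\subseteq F\subseteq L^+$.

Let $\xi$ be a root of $f$. The cubic field $\Q(\xi)$ is not Galois, so $f$ is irreducible over $L$. For $x\in L$ put $s(x)=f(x)(x-\xi)\in L(\xi)^\times$.

\begin{definition}
Let $H$ be the set of $h\in L^\times$ for which there are $x_{ij}\in L$, with $i\in\{1,2\}$ and $j\in\{1,2,3,4\}$, such that
\begin{itemize}
\item $s(x_{ij})\equiv s(x_{i1})$ modulo $L(\xi)^{\times2}$, for all $i$ and $j$;
\item $s(x_{11})s(x_{21})\equiv s(x_0)$ modulo $L(\xi)^{\times2}$;
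\item $h\equiv f(x_{i1})f(x_{i2})f(x_{i3})f(x_{i4})$ modulo $L^{\times2}$, for both $i$.
\end{itemize}
\end{definition}

Writing elements of $L(\xi)$ in the basis $1,\xi,\xi^2$, we see that $H$ is defined by a fixed formula whose parameters are $x_0$ and the coefficients of $f$.

\begin{lemma}\label{lem:H}
\begin{enumerate}[{\rm (a)}]
\item If $h\in H$, then $\iota h$ is a square in $\Omega$ for every $\iota$.
\item For every number field $F$ with $F_0\subseteq F\subseteq L^+$, the set $H\cap F$ is abundant.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Extend $\iota$ to $L(\xi)$ by $\xi\mapsto\xi_3$, and omit it from the notation. In $\Omega$, the element $s(x)$ has the square class of $(x-\xi_1)(x-\xi_2)$. This is trivial if $|x|\ge|4|$. If $|x|<|4|$, then $x-\xi_3$ is a square. So whenever $s(x)$ is not a square, it has the same square class as $f(x)$.

Now $s(x_0)$ is not a square, so for some $i$ the four elements $s(x_{ij})$ lie in one nontrivial square class. The four elements $f(x_{ij})$ lie in that same class, and their product is a square.

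(b) Embed $H^1(F,E[2])$ in $F(\xi)^\times/F(\xi)^{\times2}$ in the usual way. The Kummer map of a twist $Dy^2=f(x)$ sends $(x,y)$ to the class of $D(x-\xi)$, which is the class of $s(x)$. Apply Theorem \ref{thm:twists} to $z=\delta(x_0,1)$, the class of $s(x_0)$.

Let $d^{(1)},\dots,d^{(4)}\in Z$. For each $i$ and $j$ there is a point of $E^{D_id^{(j)}}(F)$ with Kummer class $s_i\neq0$. Let $x_{ij}$ be its abscissa. Then $f(x_{ij})\equiv f(x_0)D_id^{(j)}$ modulo squares. These $x_{ij}$ show that $d^{(1)}d^{(2)}d^{(3)}d^{(4)}\in H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\varepsilon$ be a power of $p$ with $|\varepsilon|<|4\,\iota\pi|^2$ for all $\iota$. The curve $y^2=\pi+\varepsilon/(x^2-\pi)$ is geometrically integral, so it has points over all but finitely many completions of $F_0$. Choose $\pi'\in F_0^\times$ that is a square at each exceptional place not above $p$, and is in the square class of $\pi$ at each place above $p$. Then
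\[
\phi(x,y,u)=\Big(y^2-\pi-\frac{\varepsilon}{x^2-\pi}\Big)(u^2-\pi')
\]
has a zero over every completion of $F_0$ at a place not above $p$. Define
\[
B=\Big\{\frac1{h-\pi}:h\in H\Big\}\cup\Big\{\frac1{\phi(x,y,u)}:x,y,u\in L\Big\}\cup\Big\{\frac x{x^2-\pi}:x\in L\Big\}.
\]
By Lemma \ref{lem:H}(a), by \eqref{eq:gap} and by its analogue for $\pi'$, no denominator vanishes and $B$ is $p$-bounded. Form $B_1$ and $B_2$ as in Theorem \ref{thm:additive}. Then $\cN_0=B+B_2B_2$ is also $p$-bounded.

We claim that $\cN_0\supseteq p\,\cO_{L^+,p}$. Let $F$ be a number field with $F_0\subseteq F\subseteq L^+$, and put $R=\cO_{F,p}$. The function $\phi$ is $p$-bounded on $R^3$. By weak approximation, it takes arbitrarily small values on $R^3$ at any given finite set of places not above $p$. Hence $B\cap F$ satisfies the hypotheses of Theorem \ref{thm:additive} for the abundant set $H\cap F$. So $B_2B_2\supseteq p^kR$ for some $k$, which may depend on $F$.

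The third part of $B$ removes this dependence. For $y\in pR$, the equation $x/(x^2-\pi)=y$ is solvable in each completion of $F$ above $p$, since $1+4\pi y^2$ is a square there. By weak approximation, some $x\in F$ has $y-x/(x^2-\pi)\in p^kR$. Thus $y\in\cN_0$, and the claim follows.

For $x\in\cO_{L,p}$, both $x+\bar x$ and $(x-\bar x)/\sqrt{-1}$ lie in $\cO_{L^+,p}$. So
\[
\cN=\cN_0+\sqrt{-1}\,\cN_0
\]
is $p$-bounded and contains $2p\,\cO_{L,p}$. It is defined by a formula that depends on neither $p$ nor $L$, with parameters $\pi,\pi',\varepsilon,x_0,\sqrt{-1}$ and the coefficients of $f$. Proposition \ref{prop:criterion} now defines $\cO_L$, and Theorem \ref{thm:MRS} defines $\Z$. A decision procedure for the theory of $L$ would therefore give one for the theory of $\Z$.
\end{proof}

\begin{remark}
The sets $\cN$ are existentially definable, but the definition of $\cO_L$ quantifies universally over their parameters. We make no claim about the existential theory of $\Q^{\rm ab}$. Nor does the method apply to the maximal solvable extension of $\Q$, where every element is a square and Lemma \ref{lem:pi} fails.
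\end{remark}

\end{document}
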